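\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\def\BE#1{\begin{equation}\label{#1}}
\def\EE{\end{equation}}
\def\eref#1{(\ref{#1})}
\def\lra{\longrightarrow}
\def\ov#1{\overline{#1}}
\def\wh#1{\widehat{#1}}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\cE{\mathcal E}\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cW{\mathcal W}
\def\al{\alpha}\def\de{\delta}\def\la{\lambda}\def\om{\omega}\def\si{\sigma}
\def\ve{\varepsilon}\def\vt{\vartheta}\def\ze{\zeta}\def\na{\nabla}
\def\Si{\Sigma}\def\Om{\Omega}
\def\fI{\mathfrak i}\def\x{\mathbf x}\def\y{\mathbf y}
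\def\tnd{\textnormal d}\def\prt{\partial}\def\dbar{\bar\partial}
\def\Im{\textnormal{Im}\,}\def\Re{\textnormal{Re}\,}
\def\sgn{\textnormal{sgn}}\def\wt{\textnormal{wt}}
\def\GW{\textnormal{GW}}\def\Res{\textnormal{Res}}

\begin{document}

\title{Real Gromov-Witten Theory and the Kauffman Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the two-variable Kauffman polynomial of every knot is a signed count of
real pseudoholomorphic curves, of all genera, in the resolved conifold.
This is the uncolored case of the large~$N$ duality for knots in orthogonal and
symplectic Chern-Simons theory, predicted in the work of Sinha-Vafa,
Bouchard-Florea-Mari\~no, and Mari\~no.
Following Georgieva-Zinger, we obtain the signs from homotopy classes of isomorphisms
of real bundle pairs.
We then compare the signs of the normalization and of the two smoothings of a one-nodal
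real curve, and find that the codimension-one walls of real Gromov-Witten theory
impose exactly the Kauffman skein relations.
In particular, the constant term of the Kauffman polynomial counts holomorphic
M\"obius bands.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

Large $N$ duality predicts that the knot polynomials of Chern-Simons theory count
holomorphic curves.
For the unitary groups, this prediction is due to Ooguri-Vafa~\cite{OV};
its uncolored case, which concerns the HOMFLYPT polynomial, is a theorem of
Ekholm-Shende~\cite{ES}.
For the orthogonal and symplectic groups, the dual geometry proposed in~\cite{SV} is the
quotient of the resolved conifold by a free anti-holomorphic involution.
According to \cite{BFM,Mar}, the Kauffman polynomial of a knot should count curves in this
quotient, orientable or not, with boundary on a Lagrangian determined by the knot.
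A proof needs signs for curves with non-orientable domains and a geometric source for
the unoriented skein relations.

This paper provides both and establishes the prediction for the Kauffman polynomial of
every knot; see Theorem~\ref{main_thm}.
We count the real curves in~$T^*S^3$, of all topological types, weighting each by the
Kauffman polynomial of its real locus.
By Theorem~\ref{inv_thm}, this count does not depend on the almost complex structure.
For one such structure, there is a single curve and its real locus is the knot.
For another, the curves are those of the resolved conifold.

\subsection{Terminology and setup}
\label{setup_subs}

Let $M=S^3\subset\R^4$ be the zero section of $X=T^*M$, and set
$$\vt=-\sum_j p_j\tnd q_j,\qquad \om=\tnd\vt,\qquad \phi(q,p)=(q,-p).$$
We orient~$M$.
This orients the fibers of~$X$ and determines a generator $[S^2]$ of $H_2(X-M;\Z)$.
For $\ve\ge0$, let $Q_{\ve}\subset\C^4$ be the $\ve$-level set of the standard
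quadratic form. The map
\BE{Q_e}\x+\fI\y\lra\big(\x/|\x|,|\x|\y\big)\EE
identifies $Q_{\ve}$ with $X$ if $\ve>0$ and $Q_0-0$ with $X-M$.
It takes the standard symplectic form to~$\om$ and the conjugation to~$\phi$.
We write $I_{\ve}$ for the complex structure of~$Q_{\ve}$.

The isotropic planes $\Lambda\subset\C^4$ form two families, each parametrized by~$\P^1$.
The \textsf{resolved conifold} $Y\approx\cO_{\P^1}(-1)^{\oplus2}$ is the space of pairs
$(\Lambda,e)$, with $\Lambda$ in one fixed family and $e\in\Lambda$.
Thus, $Y-\P^1=X-M$.
A reflection interchanges the two families, so we can choose the family
for which $[\P^1]=[S^2]$.
Since $\Lambda\cap\ov\Lambda=0$, the conjugation preserves this family and $\phi$ extends
to a free involution on~$Y$.
We pull $\om$ and $\vt$ back to~$Y$ from~$\C^4$.

Let $K\subset M$ be a knot and $r$ be the universal constant of Lemma~\ref{flat_lmm}.
After an isotopy, $K$ is the core of a real-analytically embedded \textsf{tube}
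$$\big\{(q_0,q_1,q_2)\in(\R/\Z)\times\R^2:\,q_1^2+q_2^2\le(r+1)^2\big\}\subset M$$
with oriented coordinates such that $\prt_{q_1}$ is the Seifert framing.
Extend the flat metric of the tube to a metric~$g$ on~$M$, and let $J_g$ be the
almost complex structure of the Sasaki metric on~$X$.
Over the tube, $Z_j=q_j+\fI p_j$ are flat holomorphic coordinates.
The \textsf{conormal Lagrangian} of~$K$ is
$$L=\big\{q_1=q_2=0,~p_0=1\big\}\approx S^1\times\R^2 .$$
It lies in $X-M\subset Y$.
Let $\wh L=L\sqcup\phi(L)$ and $U_L$ be the closed $1/4$-neighborhood of~$\wh L$.
The annuli
$$A_b=\big\{|p_0|\le1,~Z_1=\fI b,~Z_2=0\big\},\qquad b\in\R,$$
are $J_g$-holomorphic and have boundary on~$\wh L$.

\begin{dfn}\label{adm_dfn}
An almost complex structure $J$ on $X$ or on $Y$ is \textsf{admissible} if $\phi^*J=-J$,
$J=J_g$ on $U_L$ and outside of a compact set, and
\begin{enumerate}[label=$\bullet$,leftmargin=*,nosep]
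\item in the case of $X$: $J$ is $\om$-tame and equals $\psi^*I_1$ near~$M$, for a
$\phi$-equivariant diffeomorphism~$\psi$ between neighborhoods of~$M$ that fixes $M$ pointwise;
\item in the case of $Y$: $J$ is $\om$-tame on $Y-\P^1$ and is the complex structure
of~$Y$ near~$\P^1$.
\end{enumerate}
\end{dfn}

\begin{dfn}\label{curve_dfn}
A \textsf{real $J$-curve} is a $J$-holomorphic map $u$ from a compact bordered
Riemann surface~$\Si$ with an anti-holomorphic involution~$\si$, taken up to
reparametrization, such that every component of~$\Si$ has positive $\om$-area,
$$u\circ\si=\phi\circ u,\qquad u(\prt\Si)\subset\wh L,\qquad\hbox{and}\qquad
\int_{\prt_+\Si}u^*\vt=1,$$
where $\prt_+\Si$ is the union of the boundary circles mapped to~$L$.
\end{dfn}

The total $\om$-area of $u$ is~2. The area of each component is an integer, which is even
if the component is preserved by~$\si$.
Thus, $\Si$ is connected or consists of two components interchanged by~$\si$, and
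$\Si/\si$ is a connected, possibly non-orientable, surface.
We set $\chi(u)=\chi(\Si/\si)\le1$.

If $u$ is an immersion, let $N_u$ be its normal bundle.
The \textsf{normal Cauchy-Riemann operator}~$D_u$ acts on the sections of~$N_u$ that
commute with the involutions and are tangent to~$\wh L$ along~$\prt\Si$.
A \textsf{framing} of~$u$ is a nowhere zero section~$\nu$ with these two properties.
If $u$ is an embedding, $\nu$ frames the unoriented link $\R u=u(\Si^{\si})$ in~$M$ and
the oriented link $\prt u=u(\prt_+\Si)$ in~$L$.
Pushing the interior of an embedding~$u$ slightly along~$J\nu$ gives a map~$u'$ to $X-M$.
Its \textsf{degree} $d(u,\nu)\in\Z$ is defined by
$$[u']=[A_1]+d(u,\nu)[S^2]\in H_2\big(X-M,\wh L;\Z\big).$$
For a curve in $Y$, $\R u$ is empty and $d(u)=d(u,\nu)$ is the coefficient of $[\P^1]$
in $[u]-[A_1]$.

We call an admissible $J$ \textsf{$k$-regular} if every real $J$-curve~$u$ with
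$-\chi(u)\le k$ is an embedding, has invertible~$D_u$, meets $\wh L$ only along~$\prt\Si$,
and (in the case of~$Y$) misses~$\P^1$.
We call $J$ \textsf{regular} if it is $k$-regular for every~$k$.

\subsection{Skein relations and counts of real curves}
\label{main_subs}

In a ball with oriented coordinates $(x,y,w)$, consider four tangles framed by~$\prt_w$.
In $T_+$ and~$T_-$, the $x$-axis passes above and below the $y$-axis, respectively.
The tangles $T_0$ and~$T_{\infty}$ are the hyperbolas $\{xy=s,\,w=0\}$ with $s<0$ and $s>0$,
respectively.
If the axes have their standard orientations, $T_+$ is a positive crossing and
$T_0$ is its oriented smoothing.

The \textsf{Kauffman polynomial}, in its Dubrovnik form~\cite{Kau}, is the invariant~$F$
of framed unoriented links in~$M$ such that $F(\emptyset)=1$,
\BE{Kau_e}F(T_+)-F(T_-)=z\big(F(T_0)-F(T_{\infty})\big),\EE
a right-handed twist of the framing multiplies $F$ by~$a$, and a split zero-framed unknot
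multiplies $F$ by
\BE{de_e}\de=1+\frac{a-a^{-1}}{z}=1+\frac{\la-\la^{-1}}{z},
\qquad\hbox{where}\quad \la=-a^{-1}.\EE
It takes values in the subring $\cR=\Z[a^{\pm1},z,\de]$ of $\Z[a^{\pm1},z^{\pm1}]$.
We write $F_K$ for its value on~$K$ with the Seifert framing.

Orient $L$ by $\tnd Z_0\wedge\tnd Z_1\wedge\tnd Z_2|_L$.
A \textsf{boundary weight} is a $\Z[z]$-valued invariant~$\na$ of the framed oriented
links in~$L$ homologous to~$\prt A_0\cap L$ such that
\BE{Con_e}\na(T_+)-\na(T_-)=z\na(T_0),\EE
$\na$ changes sign under a twist of the framing, and $\na$ vanishes if a nonempty sublink
is split off by a ball.
The basic example is the \textsf{Conway weight}.
To define it, identify $L$ with a standard solid torus in~$\R^3$.
Then evaluate the Conway polynomial at~$-z$, and multiply by $-1$ if the total
self-linking number is odd.
We choose the identification so that the Conway weight is~1 on the circle
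$\ell=\prt A_0\cap L$ framed by~$\prt_{p_1}$.

In Section~\ref{sign_sec}, we attach a sign $\sgn(u,\nu)$ to every framed real curve with
invertible~$D_u$. Define
$$\wt(u,\nu)=z^{-\chi(u)}\la^{d(u,\nu)}F(\R u,\nu)\,\na(\prt u,\nu)\in z^{-\chi(u)}\cR.$$
By Corollary~\ref{indep_crl}, the product $\sgn(u,\nu)\wt(u,\nu)$ does not depend on~$\nu$.

\begin{thm}\label{main_thm}
Let $K\subset S^3$ be a knot and $\na$ be a boundary weight.
A generic admissible almost complex structure $J$ on the resolved conifold~$Y$ is regular.
For every regular~$J$, there are finitely many real $J$-curves of each Euler characteristic and
\BE{main_e}\sum_u\sgn(u,\nu)\,\na(\prt u,\nu)\,z^{-\chi(u)}\la^{d(u)}
=\na(\ell)\,F_K\big(-\la^{-1},z\big)\in\Z[\la^{\pm1}]((z)).\EE
In particular, the count with the Conway weight is the Kauffman polynomial of~$K$.
\end{thm}

\begin{thm}\label{inv_thm}
Let $K$ and $\na$ be as above and $k\ge0$.
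If $J$ is a $k$-regular almost complex structure on $X=T^*S^3$, the sum
$$\GW_{\le k}(J)=\sum_{-\chi(u)\le k}\!\!\sgn(u,\nu)\,\wt(u,\nu)$$
over the real $J$-curves is finite.
Modulo $z^{k+1}\cR$, it is independent of~$J$ and equals~$\na(\ell)F_K$.
\end{thm}

The sums above run over embedded curves, and no virtual techniques are involved.
The prediction of \cite{BFM,Mar} also covers links and colored polynomials.
Multiply covered curves enter in these cases, as they may for almost complex structures
not allowed by Definition~\ref{adm_dfn}. We make no claims about them.

\subsection{Previous results and sources of ideas}
\label{prev_subs}

The duality of~\cite{SV} without a knot is confirmed by Georgieva-Ionel~\cite{GI}, who
compute the real Gromov-Witten invariants of the resolved conifold.
For the unknot, the prediction is checked in~\cite{BFM} by formal localization.
The tests for other knots in \cite{BFM,Mar} concern the integrality properties that it imposes on
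the knot polynomials.
We know of no earlier identification of the Kauffman polynomial of a non-trivial knot with
a count of holomorphic curves.

Our starting point is the approach of Georgieva-Zinger~\cite{GZ}.
They orient determinant lines through homotopy classes of isomorphisms of real bundle pairs
and extend these isomorphisms over one-nodal curves.
This joins the moduli spaces for all types of involutions into one oriented space,
as proposed in~\cite{Liu}.
Proposition~\ref{isom_prp} below is a rank~2 bordered version of \cite[Proposition~5.2]{GZ}.

The overall plan is that of~\cite{ES}: weight the curves by skein classes, compute with
one annulus on a shifted conormal, and pass through the conifold transition.
The relation~\eref{Con_e} is the hyperbolic wall-crossing of~\cite{ES}.
The use of the Conway specialization on the boundary is from Shende-Zhang~\cite{SZ}.
The degree $d(u,\nu)$ is a framed relative of Viro's encomplexed writhe~\cite{Viro}.
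Making a Cauchy-Riemann operator injective by adding an anti-linear term is a device of
\cite{Taubes,LP}.
The main new ingredients are the sign of a framed real curve and the comparison of
Proposition~\ref{wall_prp}, which produce \eref{Kau_e} and~\eref{de_e}.

\section{Examples, properties, and applications}
\label{examples_sec}

The form $\om$ degenerates along $\P^1\subset Y$.
We first check that the curves in Theorem~\ref{main_thm} are nevertheless curves with
Lagrangian boundary in a real symplectic manifold.

\begin{prp}\label{sympl_prp}
There is a closed 2-form $\eta$ on~$Y$ with $\phi^*\eta=-\eta$, $\eta|_L=0$, and
$\int_{\P^1}\eta=1$ such that each admissible~$J$ is tamed by $\om+t\eta$
for all sufficiently small $t>0$.
\end{prp}

\begin{proof}
Let $\eta_0$ be the pullback of the $\textnormal{SO}(4)$-invariant form of area~1 on~$\P^1$.
On $X-M$, it is pulled back from the unit cosphere bundle.
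The radial projection takes the component of~$U_L$ containing~$L$ into the product of the tube
and a hemisphere, where $\eta_0$ has a primitive.
Pull this primitive back and multiply it by a cutoff function of the distance to~$L$,
obtaining a 1-form~$\beta$.
Set $\eta=\eta_0-\tnd\beta+\phi^*\tnd\beta$.
Near~$\P^1$, the form $\om+t\eta$ is K\"ahler.
Away from~$\P^1$, $\eta$ is bounded in the Sasaki metric, and so $\om+t\eta$ tames~$J$ for small~$t$.
\end{proof}

If $u$ is a curve in $Y$ and $\prt u$ is connected, let $\sgn(u)$ be its sign with respect to
the Seifert framing of $\prt u\subset\R^3$.

\begin{crl}\label{Mobius_crl}
Let $J$ be a regular almost complex structure on~$Y$.
The coefficients of $z^{-1}\la^d$ and of~$z^0\la^d$ in $F_K(-\la^{-1},z)$ are the signed numbers
of degree~$d$ real $J$-curves such that $\Si/\si$ is a disk and a M\"obius band, respectively.
The total number of such M\"obius bands is odd for every knot.
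\end{crl}

\begin{proof}
We apply Theorem~\ref{main_thm} with the Conway weight.
If $\chi(u)\ge0$, then $\Si/\si$ is a disk, an annulus, or a M\"obius band.
The Conway polynomial of a knot lies in $1+z^2\Z[z]$, and that of a two-component link lies
in~$z\Z[z]$. This gives the first claim.
The second holds because $F=1$ on all links if $a=1$.
\end{proof}

\begin{eg}
For the unknot, $F_K=(\la-\la^{-1})z^{-1}+1$. The three terms count disks of degrees~$\pm1$
and M\"obius bands of degree~0. For the right-handed trefoil,
\begin{equation*}\begin{split}
F_K&=\de\big(2a^{-2}-a^{-4}+(a^{-3}-a^{-5})z+(a^{-2}-a^{-4})z^2\big)\\
&=\big(-2\la+3\la^3-\la^5\big)z^{-1}+\big(3\la^2-3\la^4+\la^6\big)+O(z).
\end{split}\end{equation*}
Its conormal Lagrangian thus bounds at least 7 holomorphic M\"obius bands in~$Y/\phi$
for every regular~$J$.
\end{eg}

\section{Outline of the main proofs}
\label{outline_sec}

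\subsection{The orientability problem}

The normal bundle $N_u$ has rank~2, and a complex volume form on~$X$ identifies
its determinant with~$T^*\Si$.
A framing then determines a homotopy class of isomorphisms $N_u\approx\C\oplus T^*\Si$.
The right-hand side carries a connected family of invertible Cauchy-Riemann operators,
which orients~$\det D_u$.
The framing thus takes the place of the spin structure in~\cite{GZ}.
Its advantage is that it is local: the vertical framing near a node serves simultaneously
for the normalization and for both smoothings.

\subsection{The codimension-one boundary problem}

Along a generic path of almost complex structures, a real curve $u$ can acquire a double point
$u(n_1)=u(n_2)$ in three ways:
\begin{enumerate}[leftmargin=.4in,nosep]
\item[(H)] $n_1,n_2\in\Si^{\si}$;
\item[(E)] $n_2=\si(n_1)$;
\item[(B)] $n_1,n_2\in\prt_+\Si$, in which case there is a conjugate double point on~$\phi(L)$.
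\end{enumerate}
At such a moment, the weight of $u$ jumps.
A second family of curves, with $\chi$ lower by~1, passes through the same nodal curve.
It is parametrized by the smoothing parameter~$s$, which takes both signs in the cases
(H) and~(E), and its weight also jumps.
Table~\ref{wall_tbl} lists the two jumps with their relative sign, which is determined in
Section~\ref{ext_sec}.
In each row, they add up to zero.
The summand~1 in~\eref{de_e} is the weight of the crosscap that replaces a vanishing real circle.

\begin{table}[ht]
\begin{center}
\renewcommand\arraystretch{1.4}
\begin{tabular}{||c|c|c|c||}
\hline\hline
node& jump along the normalizations& jump along the smoothings& relation\\
\hline
(H)& $F(T_+)-F(T_-)$& $z\big(F(T_{\infty})-F(T_0)\big)$& \eref{Kau_e}\\
(E)& $\la^{-1}-\la$& $z(\de-1)$& \eref{de_e}\\
(B)& $\na(T_+)-\na(T_-)$& $-z\na(T_0)$& \eref{Con_e}\\
\hline\hline
\end{tabular}
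\end{center}
\caption{The jumps of the weights at a nodal curve, up to a common factor in each row.}
\label{wall_tbl}
\end{table}

All these nodes lie on $M$ or~$\wh L$, near which $J$ is integrable.
The smoothings can therefore be obtained from the Implicit Function Theorem, without a gluing
construction.
Theorem~\ref{main_thm} follows from Theorem~\ref{inv_thm} by letting $\ve\lra0$ in~$Q_{\ve}$.

\section{Notation and review}
\label{prelim_sec}

In this section, we adapt the standard facts about $J$-holomorphic curves to
Definitions~\ref{adm_dfn} and~\ref{curve_dfn}.

\subsection{Almost complex structures}

The Cayley transform $J\lra(J+J_g)^{-1}(J-J_g)$ identifies the $\om$-tame almost complex
structures with a convex set, compatibly with~$\phi$.
All interpolations below are convex combinations in this sense.
An \textsf{admissible path} on~$X$ is a smooth path $(J_t)_{t\in[0,1]}$ of admissible
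structures for which the compact set in Definition~\ref{adm_dfn} can be chosen independently of~$t$
and $\psi_t$ can be chosen smoothly in~$t$.

\begin{lmm}\label{J_lmm}
Any two admissible structures on $X$ are joined by an admissible path.
There is an admissible structure on~$X$ which equals $J_g$ over $\{q_1^2+q_2^2\le r^2\}$.
\end{lmm}

\begin{proof}
If $\psi$ is equivariant and fixes~$M$, then $\tnd\psi=1\oplus B$ on $TM\oplus T^*M$.
The structure $\psi^*I_1$ is $\om$-tame along~$M$, and so near~$M$, if and only if
$\langle Bp,p\rangle>0$ for $p\ne0$ in the round metric.
This condition is convex.
Two such maps~$\psi$ can be combined, with a constant coefficient or with a cutoff function on~$M$,
by taking their convex combination in $\C^4$ and retracting equivariantly to~$Q_1$.
With a constant coefficient, this gives the required path near~$M$. We extend it over~$X$ by interpolation.

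The analytic embedding of the tube extends to a holomorphic map $\psi$ in the coordinates~$Z_j$,
defined near the zero section over the tube and satisfying $\psi^*I_1=J_g$.
Combine it with the identity near the boundary of the tube, and interpolate the resulting structure
with~$J_g$ away from~$M$.
\end{proof}

Let $J$ be an admissible structure on~$Y$, equal to $I_0$ on $\{0<|p|\le 2p_*\}$ for some small $p_*>0$.
For $\ve>0$, let $J^{\ve}$ equal $I_{\ve}$ on $\{|p|\le p_*\}$ and $J$ on $\{|p|\ge2p_*\}$,
and interpolate between $I_{\ve}$ and~$I_0$ by a fixed cutoff function in between.
Since $I_{\ve}$ is the pullback of~$I_1$ by a dilation of the fibers,
$J^{\ve}$ is an admissible structure on~$X$.
It converges to $J^0\equiv J$ smoothly on $X-M$ as $\ve\lra0$.

\subsection{Real curves and transversality}

\begin{lmm}\label{flat_lmm}
There is a universal constant $r$ with the following property.
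Suppose $J$ is admissible or $J=J_g$, $u$ is a real $J$-curve, and $J=J_g$ on the $r$-ball around
some point of~$u(\prt\Si)$. Then $u$ is a parametrization of~$A_0$.
\end{lmm}

\begin{proof}
The ball lies in the flat space $(\C/\Z)\times\C^2$, where $\wh L=\{\Im Z_0=\pm1\}\times\fI\R^2$.
By the monotonicity formula and Schwarz reflection, there is a universal $c_0>0$ such that
$u$ has area at least~$c_0$ in every flat ball of radius~$1/4$ centered on its image.
Since the total area is~2, the component of~$u$ through the given point stays in the $r$-ball
if $r$ is large.
Its projection to~$\C^2$ has boundary on~$\fI\R^2$, thus has zero area, and is a constant $b\in\fI\R^2$.
By the maximum principle, its projection to~$\C/\Z$ is a branched cover of the annulus
$\{|\Im Z_0|\le1\}$, whose area is~2.
Thus, this component is all of~$\Si$ and the cover has degree~1. Since $u$ is real, $b=0$.
\end{proof}

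\begin{crl}\label{bound_crl}
If $J$ is admissible and $J=J_g$ on $\{|p|\ge R\}$, every real $J$-curve lies in $\{|p|\le R+r+1\}$.
\end{crl}

\begin{proof}
By Lemma~\ref{flat_lmm}, this holds for the boundary.
Since $-\tnd(|p|^2/2)\circ J_g=\vt$, the function $|p|^2\circ u$ is subharmonic where $|p|>R$.
\end{proof}

\begin{lmm}\label{simple_lmm}
If $J$ is admissible, the injective points of a real $J$-curve are dense in its domain.
\end{lmm}

\begin{proof}
Near $u^{-1}(\wh L)$, the map $u$ is real-analytic up to the boundary, and so $u^{-1}(\wh L)$
is a finite graph.
Over the complement of~$\wh L$, $u$ is proper.
It thus factors through branched covers of distinct simple curves~$C_j$, of total degrees~$m_j$.
Each $C_j$ is subanalytic near~$\wh L$ and defines an integral cycle relative to~$\wh L$.
Its area $\int_{\prt C_j}\vt$ is therefore a positive integer.
If some $m_j\ge2$, then $u_*[\Si]=2[C_j]$, because the total area is~2.
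This contradicts $\int_{\prt_+\Si}u^*\vt=1$.
\end{proof}

For an admissible path $(J_t)$ and $k\ge0$, let $\cW$ be the space of pairs $(t,u)$ such that
$u$ is a real $J_t$-curve with $-\chi(u)\le k$.
We call $(t,u)$ \textsf{nodal} if $u$ is an immersion which is injective except for one double point
of type (H), (E), or~(B) (together with its conjugate), the two tangent lines there are distinct,
and $u^{-1}(\wh L)=\prt\Si$.

\begin{lmm}\label{trans_lmm}
A generic admissible structure on $X$ or on~$Y$ is regular.
Any two $k$-regular structures on~$X$ are joined by an admissible path such that
\begin{enumerate}[label=(\arabic*),leftmargin=*,nosep]
\item $\cW$ is a transversely cut out 1-manifold;
\item every element of $\cW$ is an embedding or is nodal;
\item at a nodal element, the condition $u(n_1)=u(n_2)$ is cut out transversely.
\end{enumerate}
\end{lmm}

\begin{proof}
We perturb equivariantly in $U=\{p_*<|p|<R\}-U_L$, with $p_*$ small and $R$ large.
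Every component of a real curve meets~$U$.
Otherwise, the curve would lie in $U_L\cup\{|p|\ge R\}$ and be $J_g$-holomorphic.
By Lemma~\ref{flat_lmm}, it would be~$A_0$, which meets~$U$.

By Lemma~\ref{simple_lmm}, every component thus has an open set of injective points mapped to~$U$.
Since $\phi$ acts freely on~$U$, $J$ can be varied arbitrarily near the image of such a point.
An element of the cokernel of the universal linearization vanishes on this open set and so,
by unique continuation, away from any finite set of points at which conditions are imposed.
As in \cite[Propositions~3.2.1,~3.4.2]{MS} and~\cite{OZ}, the universal moduli space is therefore
a Banach manifold, and the evaluation of holomorphic 1-jets at distinct points of~$\Si/\si$ is a submersion.
At the real and boundary points, it takes values in the jets into $M$ and~$\wh L$, respectively.

The index is zero, since the Maslov index vanishes and the complex dimension is~3.
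The codimensions of the possible coincidences are as follows.
A zero of $\tnd u$ has codimension~4, or~2 if it is a real or boundary point.
A double point not of type (H), (E), or~(B) has codimension~2 or~3.
Meeting~$\P^1$ has codimension~2.
A double point of type (H), (E), or~(B), and an interior point on~$L$, each have codimension~1.
Two of these events together, or a tangency at a double point, have codimension at least~2.
The claims now follow from the Sard-Smale Theorem.
\end{proof}

\subsection{Gromov's convergence}

The \textsf{main part} of a stable map is its restriction to the normalizations of
the components of positive $\om$-area.

\begin{lmm}\label{limit_lmm}
Let $u_i$ be real $J_i$-curves with $-\chi(u_i)\le k$.
Assume that either $J_i=J_{t_i}$ converge to~$J$ along an admissible path on~$X$, or
$J_i=J^{\ve_i}$ for an admissible~$J$ on~$Y$ and $\ve_i\ge0$ converging to~0.
\begin{enumerate}[label=(\arabic*),leftmargin=*,nosep]
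\item A subsequence converges to a stable map whose main part is a real $J$-curve $u$ with $-\chi(u)\le k$.
In the second case, the limit is taken in~$Q_0$ and $u$ is the lift of its main part to~$Y$.
\item Suppose $u$ is an immersion that misses~$\P^1$, $n\in\Si$, and $u^{-1}(u(n))=\{n\}$.
Then the convergence is smooth over a neighborhood of~$u(n)$, unless $n$ is an interior point and
some boundary circles of~$u_i$ shrink to $u(n)\in\wh L$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) The curves have area~2 and bounded topology.
By Corollary~\ref{bound_crl}, they lie in a compact set.
In the first case, Gromov's Compactness Theorem for curves with totally real boundary \cite{Ye,IS} applies,
and the limit inherits an involution as in \cite[Section~4.2]{GZ}.

In the second case, we apply the same theorem in an almost complex 8-manifold over a small disk.
Near the origin of~$\C^4$, this is the family~$Q_{\ve}$ with complex~$\ve$.
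Extend the trivialization~\eref{Q_e} of this family away from the origin to complex~$\ve$, and
define $J^{\ve}$ by the same interpolation.
Choose a horizontal distribution away from the origin which is complex near the origin and is the product
distribution on $\{|p|\ge2p_*\}$.
With the complex structure of the disk lifted to it, we obtain an almost complex structure which is standard
near $0\in\C^4$ and restricts to~$J^{\ve}$ on the fibers. The submanifold $\wh L\times\R$ is totally real.
The areas remain bounded, since $\om$ is the Euclidean form near the origin.
The limit lies in~$Q_0$, and its non-constant components lift to~$Y$ because $Y\lra Q_0$
is projective and is an isomorphism off the origin.

(2) The mean curvature of a $J$-holomorphic curve is bounded in terms of~$\na J$.
The contracted components of the limit carry no area.
Thus, the area of~$u_i$ in a small ball around~$u(n)$ converges to that of one smooth disk
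(a half-disk if $n\in\prt\Si$).
If $n\in\prt\Si$, we double the part of~$u_i$ in this ball by Schwarz reflection.
Outside of the exceptional case, we now have curves without boundary in the ball, with bounded
mean curvature and with area ratios close to~1.
By Allard's Regularity Theorem~\cite{All}, they are graphs of multiplicity one in a smaller ball,
with uniform $C^1$ bounds. Elliptic regularity gives the claim.
\end{proof}

This use of Allard's theorem is taken from~\cite{DIW}.
By Lemma~\ref{limit_lmm}, a $k$-regular~$J$ has only finitely many real curves with $-\chi\le k$.

\section{Orientations from framings}
\label{sign_sec}

\subsection{Isomorphisms induced by framings}

Let $\Om$ be the $(3,0)$-part, with respect to~$J$, of the pullback to~$X$ of the volume form of~$g$.
It has no zeros, because the fibers of~$X$ are totally real for every $\om$-tame~$J$.
It satisfies $\phi^*\Om=\ov\Om$ and equals $\frac18\tnd Z_0\wedge\tnd Z_1\wedge\tnd Z_2$ on~$U_L$.
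Its restrictions to $M$ and~$L$ are positive volume forms; for~$M$, this follows by deforming $J$ to~$J_g$.
In the case of~$Y$, we use $\Om$ on $Y-\P^1$ only.

Let $u$ be an immersed real curve.
We view $T^*\Si$ as the bundle of $(1,0)$-forms.
By a section of $\C\oplus T^*\Si$, we always mean a pair $(f,\al)$ such that
\BE{real_e}\si^*f=\ov f,\qquad \si^*\al=\ov\al,\qquad
f|_{\prt\Si}~\hbox{and}~\al|_{T\prt\Si}~\hbox{are real}.\EE

\begin{prp}\label{isom_prp}
Any framings of the circles of $\Si^{\si}$ in~$M$ and of the circles of~$\prt_+\Si$ in~$L$
extend to a framing~$\nu$ of~$u$, uniquely up to homotopy.
A framing~$\nu$ determines a homotopy class of isomorphisms
$$\Psi=(f,\al):N_u\lra\C\oplus T^*\Si$$
respecting the involutions and the boundary conditions, by the requirements
$$f(\nu)=1\qquad\hbox{and}\qquad \al(\xi)=\Om\big(\tnd u(\cdot),\xi,\nu\big).$$
\end{prp}

\begin{proof}
The given circles form the boundary of the surface~$\Si/\si$.
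A framing of $u$ is an extension over this surface of a section of a bundle with fiber $\C^2-0$.
This fiber is 2-connected, which gives the first claim.
The homomorphism~$\al$ is onto, has kernel~$\C\nu$, and respects the involutions and the boundary conditions
by the properties of~$\Om$.
The possible~$f$ form a nonempty affine space.
\end{proof}

Fix a $\si$-invariant metric on~$\Si$, with area form~$\tnd A$.
Let $m\ge0$ be a $\si$-invariant function which is not identically zero on any component.
Define a real Cauchy-Riemann operator on $\C\oplus T^*\Si$ by
\BE{P_e}P(f,\al)=\big(\dbar f-m\ov\al,~\tnd\al-\fI m\ov f\,\tnd A\big).\EE
It preserves the symmetry in~\eref{real_e}, since $\si^*\tnd A=-\tnd A$.

\begin{lmm}\label{P_lmm}
The operator $P$ is invertible.
\end{lmm}

\begin{proof}
The indices of the two summands are $\chi(u)$ and $-\chi(u)$, and so $P$ has index~0.
If $P(f,\al)=0$, then
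\BE{Stokes_e}\tnd(f\al)=m\,\ov\al\wedge\al+\fI m|f|^2\tnd A
=\fI m\big(|\al|^2+|f|^2\big)\tnd A.\EE
The integral of $f\al$ over $\prt\Si$ is real.
Thus, $(f,\al)$ vanishes where $m>0$ and, by unique continuation, everywhere.
\end{proof}

The real Cauchy-Riemann operators on $N_u$ form an affine space, which contains $D_u$ and
the invertible operator $\Psi^{-1}P\Psi$.
Transporting the tautological orientation of the determinant line of the latter
orients $\det D_u$.
The choices of $f$, $m$, and the metric form a connected set.
This orientation thus depends only on the homotopy class of~$\nu$ and is continuous in families.
If $D_u$ is invertible, we define $\sgn(u,\nu)=1$ if it is the tautological orientation
of~$\det D_u$, and $\sgn(u,\nu)=-1$ otherwise.

\subsection{Changes of the framing}

\begin{lmm}\label{twist_lmm}
Suppose $\nu'$ is obtained from $\nu$ by one right-handed twist along one circle of
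$\Si^{\si}$ or~$\prt_+\Si$.
\begin{enumerate}[label=(\arabic*),leftmargin=*,nosep]
\item The orientations of $\det D_u$ determined by $\nu$ and~$\nu'$ are opposite.
\item If $u$ is an embedding, $d(u,\nu')-d(u,\nu)$ is~1 for a circle of~$\Si^{\si}$ and~0 for
a circle of~$\prt_+\Si$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) Since $\textnormal{SL}_2\C$ is simply connected, we can take $\nu'=G\nu$ for an automorphism $G$ of~$N_u$
of determinant~1 that is supported near the given boundary circle of~$\Si/\si$ and restricts there
to a generator of $\pi_1(\textnormal{SL}_2\R)$.
Then $\Psi'=\Psi G^{-1}$.
Such an automorphism changes the stable spin structure of the real boundary condition on exactly one circle,
and so reverses the orientation of the determinant line.
For a disk, this is \cite[Proposition~8.1.7]{FOOO}.
The general case reduces to it by pinching off a collar, as in the proof of \cite[Corollary~5.7]{GZ}.

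(2) The degree depends only on $\nu|_{\Si^{\si}}$.
It changes along a homotopy $[0,1]\times\Si\lra X$ by the signed number of zeros of the fiber coordinate.
Let $\theta+\fI\tau$ be a coordinate on~$\Si$ near the given circle $\{\tau=0\}$.
To first order, the fiber coordinate of the push-off along $\nu_t=(1-t)\nu+t\nu'$ is
$(\tau,\ve\nu_t(\theta))\in\R\oplus\R^2$, where the first summand is tangent to the circle.
Its zeros in the coordinates $(t,\theta,\tau)$ are counted by the winding number of~$\nu'$
relative to~$\nu$, which is~1.
\end{proof}

Since $-\la a=1$ and $\na$ changes sign under a twist, we obtain the following.

\begin{crl}\label{indep_crl}
If $u$ is an embedding, the product of $\wt(u,\nu)$ with the orientation of $\det D_u$ determined
by~$\nu$ is independent of~$\nu$.
\end{crl}

\begin{lmm}\label{annulus_lmm}
Suppose $J=J_g$ near $A_0$ and $u$ parametrizes~$A_0$. Then $D_u$ is invertible and
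$\sgn(u,\nu)\wt(u,\nu)=\na(\ell)F_K$.
\end{lmm}

\begin{proof}
Take $\nu=\textnormal e^{\pi\fI p_0/2}\prt_{Z_1}$.
It restricts to $\prt_{q_1}$ on~$K$ and to $\prt_{p_1}$ on~$\ell$, and $d(u,\nu)=\chi(u)=0$.
Thus, $\wt(u,\nu)=\na(\ell)F_K$.
Write $\al=f'\tnd Z_0$ and take $m$ constant. On the pairs $(f,f')$,
$$D_u=\prt_{\bar Z_0}+\frac{\pi}4\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad
P=\prt_{\bar Z_0}-m\begin{pmatrix}0&1\\1/2&0\end{pmatrix}\circ\textnormal{conjugation}.$$
By Fourier expansion, a holomorphic function on $A_0$ that is real on $\{p_0=0\}$ and takes values in
$\textnormal e^{\fI\gamma}\R$ on $\{p_0=1\}$ is constant, and it vanishes unless $\gamma\in\pi\Z$.
Thus, $D_u$ is invertible and remains so as the coefficient~$\pi/4$ decreases toward~0.
The operator~$P$ also remains invertible as $m$ decreases toward~0.
The kernel and the cokernel of~$\prt_{\bar Z_0}$ are the real constants.
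The two matrices above have determinants of the same sign on this plane, and so $\sgn(u,\nu)=1$.
\end{proof}

\section{Extensions over compactifications}
\label{ext_sec}

Fix a path as in Lemma~\ref{trans_lmm}.
The tangent line of $\cW$ at $(t,u)$ is the kernel of an operator
$$\wh D(\dot t,\xi)=\dot t\,\eta+D_u\xi,$$
where $\eta$ is determined by the derivative of~$J_t$.
A framing orients this line as follows. Deform $\wh D$ linearly to the operator
$(\dot t,\xi)\lra\Psi^{-1}P\Psi\xi$, orient the kernel of the latter by~$\prt_t$, and transport this orientation back.
If $D_u$ is invertible, the projection $\cW\lra[0,1]$ then has local degree $\sgn(u,\nu)$.

\subsection{One-nodal real curves}

Let $(t_0,u)\in\cW$ be nodal, with $u(n_1)=u(n_2)$.
Near the node, there are coordinates $(x,y,w)$ which are $J_t$-holomorphic, depend smoothly on~$t$,
and in which the branches of~$u$ through $n_1$ and~$n_2$ are the $x$-axis and the $y$-axis, respectively.
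We choose them so that $\phi$, or the reflection in~$L$ in the case~(B), is
$$(x,y,w)\lra\begin{cases}(\ov x,\ov y,\ov w),&\hbox{in the cases (H) and (B)};\\
(\ov y,\ov x,\ov w),&\hbox{in the case (E)}.\end{cases}$$
In the case (B), we arrange that $u$ covers the halves $\Im x\ge0$ and $\Im y\ge0$ of the axes.
We double all curves near this node by Schwarz reflection and treat the conjugate node by symmetry.
After replacing $w$ by~$-w$ if necessary and deforming~$\Om$, which does not change any orientations,
we can assume that
\BE{Om_e}\Om=c\,\tnd x\wedge\tnd y\wedge\tnd w,\qquad\hbox{with}\quad
c=\begin{cases}1,&\hbox{in the cases (H) and (B)};\\ \fI,&\hbox{in the case (E)}.\end{cases}\EE
The oriented real coordinates on $M$ or~$L$ are then $(x,y,w)$ in the first two cases.
In the case~(E), they are $(x',y',w)$, where $x=x'+\fI y'$ and $y=x'-\fI y'$.

Set $\ze=x+y$ and $v=x-y$.
After rescaling, the coordinates are defined near the \textsf{box} $\{|\ze|\le1,|v|\le2,|w|\le1\}$,
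which $u$ meets in the two axes only.
Consider the curves
\BE{h_e}\big(v-h_1(\ze)\big)^2=h_2(\ze),\qquad w=h_3(\ze)+h_4(\ze)v,\EE
where $h=(h_1,\ldots,h_4)$ is holomorphic on the unit disk and is close to $h^0=(0,\ze^2,0,0)$.
The function~$h_2$ has a unique critical point; we denote its critical value by~$-4s$.
For example, $h=(0,\ze^2-4s,0,0)$ describes $\{xy=s,\,w=0\}$.
The curve~\eref{h_e} is smooth if and only if $s\ne0$.
If it is invariant under the conjugation, then $s\in\R$, and its real locus is
\begin{enumerate}[label=$\bullet$,leftmargin=*,nosep]
\item $T_0$ for $s<0$ and $T_{\infty}$ for $s>0$ in the cases (H) and~(B);
\item empty for $s<0$ and an unknot, zero-framed by~$\prt_w$, for $s>0$ in the case~(E).
\end{enumerate}
In the case (B), the halves $\Im x\ge0$ and $\Im y\ge0$ of the two ends lie in the same half
of~\eref{h_e} if and only if $s<0$. Only these values of~$s$ describe bordered curves.

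\begin{lmm}\label{node_lmm}
Suppose a sequence in $\cW$ converges to a stable map with main part~$u$, and $t_i\lra t_0$.
After passing to a subsequence, either $u_i$ converges to $u$ smoothly, or it does so away from the node
and is given in the box by~\eref{h_e} with $s\ne0$ and $h\lra h^0$.
\end{lmm}

\begin{proof}
By Lemma~\ref{limit_lmm}(2), the convergence is smooth away from the node.
The part of~$u_i$ in the box is thus a branched double cover of the $\ze$-disk.
The symmetric functions of~$v$ on its fibers give the first equation in~\eref{h_e},
and $(h_1,h_2)\lra(0,\ze^2)$ by the maximum principle.
In particular, $h_2$ has two zeros, counted with multiplicity.
Every branch point is one of them, and the number of branch points is even.
If there are none, the cover consists of two graphs, which converge to the axes.
Otherwise, the zeros are simple and $(\ze,v)$ is an isomorphism onto the smooth curve given by the first equation.
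The function~$w$ then has the stated form, and $h_3,h_4\lra0$ by the maximum principle.
\end{proof}

\subsection{Smoothings of one-nodal real curves}

The projections to the $(x,y)$-plane of the two branches of an element of~$\cW$ near~$(t_0,u)$
meet in one point.
Let $w_1$ and~$w_2$ be the $w$-coordinates of the branches over this point, and set $\mu=w_1-w_2$.
This number is real in the cases (H) and~(B) and equals $2\fI\,\Im w_1$ in the case~(E).
By Lemma~\ref{trans_lmm}(3), $c\mu$ is a coordinate on~$\cW$ near~$(t_0,u)$.

Choose a framing $\nu$ of~$u$ which equals $\prt_w$ in the box.
It induces framings of all nearby curves, including those given by~\eref{h_e}, that equal~$\prt_w$ in the box.

\begin{prp}\label{wall_prp}
The invariant $J_t$-holomorphic curves that are close to~$u$ away from the node and are given by~\eref{h_e}
in the box, with $t$ near~$t_0$, form a transversely cut out interval with coordinate~$s$.
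The orientation determined by~$\nu$ on its real curves extends over $s=0$.
If $\dot s$ is the derivative of~$s$ in the positive direction of this interval and
$\dot\mu$ is the derivative of~$\mu$ in the positive direction of~$\cW$ at~$(t_0,u)$, then
\BE{wall_e}c\,\dot\mu\,\dot s>0.\EE
\end{prp}

\begin{proof}
\textit{The Fredholm problem.}
Choose an invariant tubular neighborhood of~$u$ away from the node which is adapted to~$\wh L$ and
whose fibers in the box lie in the planes $\ze=\textnormal{const}$.
Consider the triples $(t,\xi,h)$ of the following kind.
The section $\xi$ is a small invariant $C^{1,\gamma}$-section of~$N_u$, with the boundary condition,
defined off the part of the box with $|\ze|\le1/2$.
The quadruple $h$ is an invariant $C^{1,\gamma}$-quadruple near~$h^0$ on the unit disk
(on the upper half-disk, with real boundary values, in the case~(B)).
Over $1/2<|\ze|\le1$, the graph of~$\xi$ is required to be the surface~\eref{h_e}.

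Over this annulus, $h(\ze)$ is a biholomorphic function of the two points $(v,w)$ lying over~$\ze$.
The equation $\dbar h=0$ and the condition that the graph of $\xi$ be $J_t$-holomorphic
thus match there.
Together they define a smooth section of a Banach bundle over a Banach manifold.
Its zeros are the curves in the statement, and $s=0$ plays no special role in this setup.

\textit{The linearization.}
All operators below equal $\dbar$ in the box.
We restrict them to the variations that are holomorphic in the box, and restrict their targets to the forms
that vanish there.
This changes neither kernels nor cokernels, as $\dbar$ is onto on disks and annuli with free boundary.
A holomorphic variation $\dot h$ is a normal vector field along~\eref{h_e}.
By~\eref{Om_e}, an isomorphism $\Psi$ as in Proposition~\ref{isom_prp} is given in the box by
\BE{fal_e}f=\dot h_3+\dot h_4v,\qquad
\al=-\frac c2\bigg(\dot h_1+\frac{\dot h_2}{2(v-h_1)}\bigg)\tnd\ze.\EE
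If $s\ne0$, this formula produces every holomorphic pair $(f,\al)$ exactly once.
The linearization is then the operator~$\wh D$ of the smooth curve.

At $h=h^0$, we have $v=\ze$ on the first branch and $v=-\ze$ on the second.
Let $\cE$ be the space of pairs $(f,\al)$ on the domain~$\Si$ of~$u$ that satisfy~\eref{real_e} and
are holomorphic in the box, except that $\al$ may have simple poles with opposite residues at $n_1$ and~$n_2$.
Define two functionals on~$\cE$ with values in~$c\R$ by
$$\mu'(f,\al)=f(n_1)-f(n_2),\qquad \rho(f,\al)=\Res_{n_1}\al.$$
The operator $\wh D$ of $(t_0,u)$ extends to $\R\oplus\cE$.
Its restriction to $\ker\rho$ is the linearization for~$\cW$, and $\mu'$ is the differential of~$\mu$ there.
By~\eref{fal_e}, its restriction to $\ker\mu'$ is the linearization of our Fredholm problem, and on this subspace
\BE{rho_e}\rho=-\frac c4\dot h_2(0)=c\,\tnd s.\EE
By Lemma~\ref{trans_lmm}, $\wh D$ is an isomorphism on $\ker\rho\cap\ker\mu'$.
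It is thus onto on $\ker\mu'$, with a one-dimensional kernel on which $\rho\ne0$.
The first claim now follows from the Implicit Function Theorem.

\textit{The orientations.}
Choose the function $m$ in~\eref{P_e} to vanish near the box, so that $P$ also extends to~$\cE$.
By Lemma~\ref{P_lmm}, $P$ is invertible on $\ker\rho$.
Its kernel on~$\cE$ is therefore spanned by one element $e_0=(f,\al)$.
Integrating~\eref{Stokes_e} over the complement of small disks around the poles and taking the imaginary part, we find that
\BE{neg_e}-2\pi\,\mu'(e_0)\rho(e_0)=\int_{\Si}m\big(|\al|^2+|f|^2\big)\tnd A>0.\EE
In the case (B), there are four half-disks instead of two disks, with the same result.
In particular, $\mu'(e_0)\ne0$, and so $P$ is invertible on $\ker\mu'$ as well.

The isomorphisms \eref{fal_e} extend outside of the box continuously in~$s$.
The operators~$P$ for the curves of our interval then differ from the linearizations at fixed~$t$ by
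zeroth-order terms which are supported outside of the box and are continuous in~$s$.
They are invertible for all small~$s$, including $s=0$.
They thus orient the whole interval, which is the second claim.

It remains to compare the two orientations.
Deform $\wh D$ on $\R\oplus\cE$ linearly to $(\dot t,e)\lra Pe$, and orient the determinant lines along
this path by the element $\prt_t\wedge e_0$ at its end.
Let $\varphi$ be either of the real functionals $\rho/\rho(e_0)$ and $\mu'/\mu'(e_0)$.
It identifies these determinant lines with the determinant lines of the restrictions to $\ker\varphi$.
At the end of the path, it takes $\prt_t\wedge e_0$ to~$\prt_t$.
At the beginning, it therefore gives the orientation determined by~$\nu$.

Let $e_1\in\ker\rho$ and $e_2\in\ker\mu'$ be positive tangent vectors of $\cW$ and of the interval, respectively.
They form a basis of~$\ker\wh D$. By the previous paragraph, the elements
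$$\frac{\rho(e_0)}{\rho(e_2)}\,e_1\wedge e_2\qquad\hbox{and}\qquad
\frac{\mu'(e_0)}{\mu'(e_1)}\,e_2\wedge e_1$$
define the same orientation of this plane.
Thus, $\mu'(e_1)\rho(e_2)$ and $\mu'(e_0)\rho(e_0)$ have opposite signs.
Along with \eref{rho_e} and~\eref{neg_e}, this gives~\eref{wall_e}.
\end{proof}

The \textsf{jump} of the weight at a point of an oriented interval is its value after this point minus
its value before this point.
In the case~(B), we give the weight~0 to the part $s>0$ of the interval of smoothings.

\begin{crl}\label{jump_crl}
The jump of $\wt(\cdot,\nu)$ along $\cW$ at~$(t_0,u)$ and its jump along the interval of smoothings at $s=0$
add up to zero.
\end{crl}

\begin{proof}
Reversing both orientations if necessary, we can assume that $\dot s>0$.
Smoothing lowers $\chi$ by~1 and so contributes a factor of~$z$.
Push all curves off along~$J\nu$ by a fixed small amount; in the box, this is the translation $w\lra w+\fI\ve$.
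If $\mu$ and~$s$ are small enough, the resulting relative cycles miss~$M$ and have the same degree~$d_0$.
A point of an invariant curve~\eref{h_e} over the real locus of the $(x,y)$-plane has real~$w$.
Thus, the push-offs of the smoothings miss~$M$ for all smaller $\ve>0$, and the smoothings have degree~$d_0$.
In the cases (H) and~(B), the same applies to each branch of a nearby element of~$\cW$.

In these two cases, $\dot\mu>0$ by~\eref{wall_e}.
Along~$\cW$, the tangle $T_-$ thus becomes~$T_+$.
Along the smoothings, $T_0$ becomes $T_{\infty}$ in the case~(H) and disappears in the case~(B).
This gives the first and last rows of Table~\ref{wall_tbl}.

In the case (E), $c\mu=-2\,\Im w_1$, and so $\Im w_1$ decreases along~$\cW$.
The fiber coordinates are $(\Im x',\Im y',\Im w)$.
On the two branches,
$$2(\Im x',\Im y')=(\Im x,-\Re x)\qquad\hbox{and}\qquad 2(\Im x',\Im y')=(\Im y,\Re y),$$
respectively.
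The first map preserves the orientation, while the second reverses it.
Moving the first branch through~$M$ in the direction of increasing $\Im w$ thus raises the degree by~1,
and moving the second branch in the same way lowers it by~1.
The translation by~$\fI\ve$ moves through~$M$ only the branch with $\Im w_j<0$.
The degree is therefore $d_0+1$ if $\Im w_1>0$ and $d_0-1$ if $\Im w_1<0$.
Along the smoothings, a split zero-framed unknot appears in the real locus.
This gives the middle row of the table.
The claim now follows from \eref{Kau_e}, \eref{de_e}, and~\eref{Con_e}.
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{inv_thm}}}]
The sum is finite by Lemma~\ref{limit_lmm}.
Join two $k$-regular structures $J_0$ and~$J_1$ by a path as in Lemma~\ref{trans_lmm}.
For each nodal element of~$\cW$ with $-\chi<k$, add to~$\cW$ the point $s=0$ of its interval of smoothings.
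This gives a 1-manifold~$\ov\cW$.
Its boundary consists of the curves over $t=0,1$ and of the added points of type~(B).
The nodal elements and the added points form a closed discrete subset $\Gamma\subset\ov\cW$.
Along each component of $\ov\cW-\Gamma$, the links $\R u$ and~$\prt u$ move by isotopy and the degree is constant.
By Corollary~\ref{indep_crl}, the weight and the orientation make this component a 1-chain with
a coefficient in~$z^{-1}\cR$.

By Lemmas~\ref{limit_lmm} and~\ref{node_lmm} and Proposition~\ref{wall_prp}, a sequence in~$\cW$ has a subsequence
which either converges in~$\ov\cW$ or has boundary circles shrinking to an interior point of
an embedded main part.
In the latter case, these circles are eventually split from the rest of the boundary by a ball,
and the weights vanish.
The union of the components with nonzero weights is thus relatively compact in~$\ov\cW$.
These components form a finite 1-chain, and the coefficients of its boundary add up to zero.
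In other words, $\GW_{\le k}(J_1)-\GW_{\le k}(J_0)$ is the sum of the jumps at the points of~$\Gamma$.

By Corollary~\ref{jump_crl}, the jump at a nodal element with $-\chi<k$ cancels the jump at the corresponding
added point.
By the same corollary, the jump at a nodal element with $-\chi=k$ lies in~$z^{k+1}\cR$.
This establishes the independence of~$J$.

By Lemma~\ref{flat_lmm}, $A_0$ is the only real curve for the second structure provided by Lemma~\ref{J_lmm}.
By Lemma~\ref{annulus_lmm}, this structure is regular and its count is~$\na(\ell)F_K$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{main_thm}}}]
The first two claims follow from Lemmas~\ref{trans_lmm} and~\ref{limit_lmm}.
Let $J$ be regular, fix $k\ge0$, and let $S_k$ be the part of the sum in~\eref{main_e} with $-\chi(u)\le k$.
These finitely many curves lie in $X-M$ and have invertible normal operators.
For small $\ve>0$, each of them thus deforms to a unique nearby real $J^{\ve}$-curve.
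This curve is embedded, has an invertible normal operator, meets $\wh L$ only along its boundary,
and has the same sign and weight.

There are no other real $J^{\ve}$-curves with $-\chi\le k$ if $\ve$ is small.
Otherwise, Lemma~\ref{limit_lmm}(1) applied to a sequence of them with $\ve\lra0$ would give a real $J$-curve~$u$
as the main part of the limit.
By regularity, $u$ is embedded, misses~$\P^1$, and has no interior points on~$\wh L$.
By Lemma~\ref{limit_lmm}(2), the convergence would be smooth, contrary to the uniqueness above.
Thus, $J^{\ve}$ is $k$-regular, and Theorem~\ref{inv_thm} gives
\BE{Sk_e}S_k=\GW_{\le k}(J^{\ve})\equiv\na(\ell)F_K\mod z^{k+1}\cR.\EE

Since $\cR$ contains $\de$, a further step is needed to pass to the limit in~$k$.
The substitution $\la=\textnormal e^{Nz}$ defines a homomorphism
$$\Z[\la^{\pm1}]((z))\lra\Q[N]((z)),$$
which takes $\de$, and so all of~$\cR$, into $\Q[N][[z]]$.
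By~\eref{Sk_e} for all~$k$, the two sides of~\eref{main_e} have the same image.
The coefficient of $N^jz^{i+j}$ in the image of $\sum_iP_i(\la)z^i$ is the coefficient of~$\tau^j$
in $P_i(\textnormal e^{\tau})$.
The homomorphism is therefore injective, which establishes~\eref{main_e}.
\end{proof}

\end{document}
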